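\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
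\newcommand{\mat}[4]{\begin{bmatrix} #1 & #2 \\ #3 & #4 \end{bmatrix}}
\numberwithin{equation}{section}

\begin{document}
\title{Aperiodic minimal sets on compact quaternionic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in $\mathrm{PGL}_2(\mathbb{R})\times\mathrm{PGL}_2(\mathbb{Q}_p)$ or in $\mathrm{PGL}_2(\mathbb{R})\times\mathrm{PGL}_2(\mathbb{R})$. Conjectures of Katok--Spatzier and Margulis predict that every orbit of the diagonal group on the quotient is compact or dense, and that every ergodic measure is homogeneous. Lindenstrauss proved the second assertion under a hypothesis of positive entropy. We show that both predictions fail, for every prime $p$ and also in the real case. For suitable $\Gamma$ there is a continuum of non-homogeneous minimal sets, and a closed set of measure zero contains infinitely many compact orbits. The proof labels the edges of the square grid by elements of the quaternion algebra $(-3,t^2+1)$, following a self-similar function that is harmonic modulo $3$, and obtains an orbit from the lines that the labels preserve in the $2$-dimensional representations of the algebra.
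\end{abstract}

\maketitle

\section{Introduction}

Let
\[
  G=\PGL_2(K_1)\times\PGL_2(K_2),
\]
where $K_1=\RR$ and $K_2$ is either $\QQ_p$ or $\RR$, and let $A=A_1\times A_2$ be the subgroup of pairs of diagonal matrices. Suppose that $\Gamma\subset G$ is an irreducible cocompact lattice. Then $A$ acts on the right on the compact space $X=\Gamma\backslash G$. When $K_2=\QQ_p$, this action combines the geodesic flow of a Shimura curve with the Hecke correspondence at $p$. When $K_2=\RR$, it is essentially the Weyl chamber flow of a compact quotient of a product of two hyperbolic planes. Each of $A_1$, $A_2$ has many closed invariant sets, but the two together are expected to have very few.

\begin{qn}\label{qn:main}
Is every $A$-orbit in $X$ compact or dense? Is every $A$-invariant ergodic probability measure on $X$ homogeneous?
\end{qn}

Our terminology is as follows.

\begin{defn}
Let $Z\subseteq X$ be nonempty, closed, and $A$-invariant.
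\begin{enumerate}[(a)]
\item We call $Z$ \emph{homogeneous} if it is a single orbit of a closed subgroup $L$ with $A\subseteq L\subseteq G$. An $L$-invariant probability measure on such an orbit is also called \emph{homogeneous}.
\item We call $Z$ \emph{minimal} if every $A$-orbit in $Z$ is dense in $Z$, and \emph{aperiodic} if $Z$ contains no compact $A$-orbit.
\end{enumerate}
\end{defn}

We will answer both parts of Question \ref{qn:main} in the negative, for every choice of $K_2$, by constructing aperiodic minimal sets.

\subsection{Previous work}

The model for Question \ref{qn:main} is Furstenberg's theorem \cite{Furstenberg} that a closed subset of $\RR/\ZZ$ invariant under multiplication by $2$ and by $3$ is either finite or the whole circle. Katok and Spatzier \cite{KS} and Margulis \cite{Margulis} conjectured similar rigidity for diagonal groups of rank at least two acting on homogeneous spaces: ergodic measures and orbit closures should be homogeneous, unless the action has an algebraic factor of rank one on some homogeneous subspace. The exception is needed because of examples of Rees in $\SL_3(\RR)$ (see \cite[Section 1]{EKL}). It does not arise for an irreducible quotient of a product of two copies of $\PGL_2$, so Question \ref{qn:main} is one of the basic cases of these conjectures.

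The strongest positive results assume positive entropy. For the spaces considered here they are due to Lindenstrauss \cite{Lindenstrauss}, who applied them to arithmetic quantum unique ergodicity. They were extended to $\SL_n$ by Einsiedler, Katok, and Lindenstrauss \cite{EKL} and to general $S$-arithmetic quotients by Einsiedler and Lindenstrauss \cite{EL}. These theorems leave the case of zero entropy open.

In the other direction, Maucourant \cite{Maucourant} found non-homogeneous orbit closures for certain proper subgroups of the diagonal group. Shapira \cite{Shapira} and Tomanov \cite{Tomanov} found them for the full diagonal group on non-compact quotients, using orbits that run into a cusp. Recently Wang and Wei \cite{WW} constructed bounded orbits with non-homogeneous closure in $\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$, starting from bounded geodesics on the modular surface. None of these constructions applies to $X$.

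Closer in spirit to our construction are the counterexamples to the $t$-adic Littlewood conjecture over finite fields. Adiceam, Nesharim, and Lunnon \cite{ANL} obtained the first one from a self-similar tiling of the plane, and Lai and Sprang \cite{LS} treated all odd characteristics by a descent along $t\mapsto t^2$. Huang and Shi \cite{HS} constructed bounded non-closed diagonal orbits over function fields. We take from this body of work the idea of a self-similar structure depending on a variable $t$. Our structure exists in characteristic zero and has only finitely many tiles, so that $t$ can be specialized to a number.

Two further ingredients come from elsewhere. The description of diagonal orbits by labelings of the square grid goes back to Mozes \cite{Mozes}, who worked with non-archimedean factors. The identity that makes our tiles fit together is the zero curvature representation of the Hirota system, which governs Schramm's circle patterns \cite{Schramm}; see Bobenko, Mercat, and Suris \cite[Sections 10--11]{BMS}. We prove what we need of it.

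\subsection{Main result}

Fix a number field $K$, two completions $K_1=\RR$ and $K_2$ of $K$, and an element $t_0\in K$, in one of the following ways:
\begin{itemize}
\item $K=\QQ$, $K_2=\QQ_p$ for an arbitrary prime $p$, and $t_0=p$;
\item $K$ is a real quadratic field in which $2$ splits, $K_1$ and $K_2$ are its two real completions, and $t_0$ is a unit that exceeds $1$ in $K_1$.
\end{itemize}
Let $t=t_0^m$ for a positive integer $m$, let $\omega=(-1+\sqrt{-3})/2$, and consider the quaternion algebra
\begin{equation}\label{eq:B}
  B=K(\omega)\oplus K(\omega)J,\qquad J^2=t^2+1,\qquad Jz=\bar zJ\quad(z\in K(\omega)).
\end{equation}

\begin{thm}\label{thm:main}
For all sufficiently large $m$, the group $B^\times/K^\times$ contains an irreducible cocompact lattice $\Gamma$ of $G$ such that $X=\Gamma\backslash G$ has a closed $A$-invariant subset $Y$ of Haar measure zero with the following properties.
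\begin{enumerate}[(a)]
\item\label{main:min} $Y$ contains $2^{\aleph_0}$ distinct aperiodic minimal sets, none of which is homogeneous. In particular, $X$ has $A$-orbits that are neither compact nor dense.
\item\label{main:meas} $Y$ supports $2^{\aleph_0}$ distinct $A$-invariant ergodic probability measures that are not homogeneous.
\item\label{main:per} $Y$ contains infinitely many compact $A$-orbits.
\end{enumerate}
\end{thm}

Thus the analogue of Furstenberg's theorem is false on $X$, the entropy hypothesis cannot be removed from the classification of measures, and a sequence of distinct compact orbits need not become dense.

In Section \ref{sec:height} we construct aperiodic integer-valued functions on a square lattice. In Section \ref{sec:labels} we turn each of them into a labeling of the edges of $\ZZ^2$ by elements of $\Gamma$, with trivial product around every square. In Sections \ref{sec:lines} and \ref{sec:orbits} we show that such a labeling determines an $A$-orbit, and that this orbit is compact only when the labeling is periodic.

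\section{Height functions}\label{sec:height}

Let $e_1,e_2$ be the standard basis of $\ZZ^2$, and put
\[
  f_1=\tfrac12(e_1+e_2),\qquad f_2=\tfrac12(e_2-e_1),\qquad \Lambda=\ZZ f_1+\ZZ f_2 .
\]
The lattice $\Lambda$ consists of the vertices and the centers of the squares of the grid $\ZZ^2$. We call the four vectors $\pm f_1,\pm f_2$ \emph{steps}.

\begin{defn}
A \emph{height function} is a function $h\colon\Lambda\to\ZZ$ with $h(0)=0$ such that, for every $x\in\Lambda$, the four \emph{increments} $h(x+f)-h(x)$, where $f$ is a step, lie in $\{-1,0,1\}$ and have a sum divisible by $3$.
\end{defn}

The set $\cH$ of height functions is compact in the topology of pointwise convergence, and $\Lambda$ acts on it by $(\tau_yh)(x)=h(x+y)-h(y)$. We call $y$ a \emph{period} of $h$ if $\tau_yh=h$.

Write $\langle n\rangle$ for the element of $\{-1,0,1\}$ congruent to $n$ modulo $3$, and put $\chi(\pm f_1)=1$ and $\chi(\pm f_2)=-1$. For $h\in\cH$ and a sign $s=\pm1$, define $H=S_sh$ on the $3\times3$ block centered at each point $3x\in3\Lambda$ by
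\begin{equation}\label{eq:subst}
\begin{aligned}
  H(3x)=H(3x\pm f_1\pm f_2)&=-h(x) &&\text{(all four choices of signs)},\\
  H(3x+f)&=-h(x)+\bigl\langle h(x+f)-h(x)+s\chi(f)\bigr\rangle &&\text{($f$ a step)}.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:subst}
The function $H=S_sh$ is a height function, and
\begin{equation}\label{eq:zero}
  H(3x+f)=H(3x+2f)
\end{equation}
for every $x\in\Lambda$ and every step $f$.
\end{lem}

\begin{proof}
Fix $x$, and write $j_f=h(x+f)-h(x)$ and $b_f=\langle j_f+s\chi(f)\rangle$. Since $3x+2f=3(x+f)-f$, we have
\[
  H(3x+2f)-H(3x+f)=-j_f-\langle j_f-s\chi(f)\rangle-\langle j_f+s\chi(f)\rangle .
\]
The three terms on the right are $-1,0,1$ in some order, which proves \eqref{eq:zero}. The increments of $H$ are therefore:
\begin{itemize}
\item at $3x$, the four numbers $b_f$;
\item at $3x+f$, the numbers $-b_f,-b_f,-b_f,0$;
\item at $3x+f+f'$, where $f$ and $f'$ are perpendicular steps, the numbers $b_f,b_{f'},-j_f,-j_{f'}$.
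\end{itemize}
All of them lie in $\{-1,0,1\}$. Each list has a sum divisible by $3$, because $\sum_fj_f\equiv0\pmod 3$ and $\chi(f)+\chi(f')=0$.
\end{proof}

The maps $S_s\colon\cH\to\cH$ are continuous and satisfy $\tau_{3y}S_s=S_s\tau_y$. The next lemma says that the blocks and the sign can be recovered from the output.

\begin{lem}\label{lem:recognize}
Let $h\in S_1\cH\cup S_{-1}\cH$ and $h'\in\cH$. If $\tau_yS_sh=S_{s'}h'$, then $y\in3\Lambda$, $\tau_{y/3}h=h'$, and $s=s'$.
\end{lem}

\begin{proof}
Let $H=S_sh$. By \eqref{eq:subst} and \eqref{eq:zero}, the relations
\[
  H(z+f)=H(z+2f),\qquad H(z\pm f_1\pm f_2)=H(z)
\]
hold both for $z\in3\Lambda$ and for $z\in y+3\Lambda$. Suppose that $y\notin3\Lambda$. If $y\equiv-f\pmod{3\Lambda}$ for a step $f$, then taking $z=3x-f$ gives $H(3x)=H(3x+f)$. Otherwise $y\equiv f+f'$ for two perpendicular steps, and
\[
  H(3x)=H(3x+f+f')=H(3x+2f)=H(3x+f).
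\]
In both cases \eqref{eq:subst} gives $h(x+f)-h(x)=-s\chi(f)\neq0$ for all $x$. This is impossible, since $h$ itself satisfies \eqref{eq:zero}.

Hence $y\in3\Lambda$ and $S_s\tau_{y/3}h=S_{s'}h'$. Restricting to $3\Lambda$ gives $\tau_{y/3}h=h'$, and evaluating at $f_1$ then gives $s=s'$.
\end{proof}

For a sequence of signs $\bfs=(s_1,s_2,\ldots)$, put
\[
  \cH_\bfs=\bigcap_{n\geq1}\ \bigcup_{y\in\Lambda}\tau_yS_{s_1}\cdots S_{s_n}\cH .
\]

\begin{prop}\label{prop:height}
\leavevmode
\begin{enumerate}[(a)]
\item\label{height:aper} The sets $\cH_\bfs$ are nonempty, compact, translation invariant, and pairwise disjoint. No element of $\cH_\bfs$ has a nonzero period.
\item\label{height:per} Infinitely many height functions have only finitely many translates.
\end{enumerate}
\end{prop}

\begin{proof}
In the $n$th union only the class of $y$ modulo $3^n\Lambda$ matters. So $\cH_\bfs$ is a decreasing intersection of nonempty compact invariant sets. If
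\[
  \tau_yS_{s_1}\cdots S_{s_{n+1}}h=S_{s'_1}\cdots S_{s'_{n+1}}h',
\]
then $n$ applications of Lemma \ref{lem:recognize} give $y\in3^n\Lambda$ and $s_i=s_i'$ for $i\leq n$. As $n$ is arbitrary, \ref{height:aper} follows. The same observation shows that the group of periods of $S_1^{n+1}0$ lies between $3^{n+1}\Lambda$ and $3^n\Lambda$, which proves \ref{height:per}.
\end{proof}

\section{Quaternionic labelings}\label{sec:labels}

Let $\Lambda^*=\frac12\ZZ^2\setminus\Lambda$ be the set of midpoints of the edges of $\ZZ^2$. The segment from $x\in\Lambda$ to $x+f$ is a diagonal of a square of side $\frac12$. The other two corners of this square lie in $\Lambda^*$; call them $y_{\mathrm{left}}$ and $y_{\mathrm{right}}$, as seen when traveling from $x$ to $x+f$. A \emph{conjugate} of $h\in\cH$ is a function $h^*\colon\Lambda^*\to\ZZ/3\ZZ$ such that
\begin{equation}\label{eq:CR}
  h^*(y_{\mathrm{left}})-h^*(y_{\mathrm{right}})\equiv h(x+f)-h(x)\pmod3
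\end{equation}
for all $x$ and $f$. The set $\Lambda^*$ is the vertex set of a square grid whose faces are centered at the points of $\Lambda$. Around the face centered at $x$, the differences prescribed by \eqref{eq:CR} add up to the sum of the increments of $h$ at $x$, which is $0$ modulo $3$. Hence $h$ has exactly three conjugates. Conversely, $h^*$ determines $h$.

\begin{defn}
A \emph{labeling} is a pair $\sigma=(h,h^*)$ consisting of a height function and a conjugate. For $v\in\ZZ^2$ and $k=1,2$, the \emph{label} of the edge from $v$ to $v+e_k$ is the element $N_k(v)\in B$ given by
\begin{equation}\label{eq:labels}
  N_1(v)=t+d+uJ,\qquad N_2(v)=1-td+uJ .
\end{equation}
Here $u=\omega^{h^*(v+e_k/2)}$, and $d=0$, $\pm\sqrt{-3}$, or $\pm\frac12\sqrt{-3}$ according as $h(v+e_k)-h(v)=0$, $\pm1$, or $\pm2$.
\end{defn}

The labelings form a compact space $\Sigma$ on which $\ZZ^2$ acts by translation. There are $15$ possible pairs $(d,u)$, and the reduced norms of the labels are
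\begin{equation}\label{eq:norms}
  \Nrd N_1=-(1+d^2),\qquad \Nrd N_2=-t^2(1+d^2),\qquad\text{where } 1+d^2\in\{1,-2,\tfrac14\}.
\end{equation}
In particular, the labels are invertible.

\begin{lem}\label{lem:flat}
For every labeling and every $v\in\ZZ^2$, we have
\[
  N_1(v)N_2(v+e_1)=N_2(v)N_1(v+e_2)\quad\text{in }B^\times/K^\times .
\]
\end{lem}

\begin{proof}
Regard $K$ as a subfield of $K_1=\RR$, take $\sqrt{-3}=i\sqrt3$, and embed $B$ in the complex $2\times2$ matrices by
\[
  z\mapsto\mat z00{\bar z},\qquad J\mapsto\mat0{t+i}{t-i}0 .
\]
An element of $B$ that maps to a scalar matrix is central. So it is enough to prove that the two products are proportional as complex matrices.

Let $\eta=-2-\sqrt3$ and $\phi(\rho)=(1+i\rho)/(i+\rho)$. We have $\phi(1)=1$, $\phi(1/\rho)=1/\phi(\rho)$, and $\phi(\phi(\rho))=1/\rho$, while
\[
  \phi(\eta)=\frac{2+i(\eta-\eta^{-1})}{\eta+\eta^{-1}}=\frac{2-2i\sqrt3}{-4}=\omega .
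\]
Consequently
\begin{equation}\label{eq:phi}
  \phi(\eta^j)=\omega^j\quad\text{and}\quad\phi(\omega^{-j})=\eta^j\qquad(j=-1,0,1).
\end{equation}
Define $w$ on $\frac12\ZZ^2$ by $w=\eta^h$ on $\Lambda$ and $w=\omega^{h^*}$ on $\Lambda^*$. Consider a square of side $\frac12$ in this grid, and let $w_1,w_2,w_3,w_4$ be the values of $w$ at its corners, counterclockwise from the southwest. By \eqref{eq:CR}, the pair $(w_3/w_1,w_4/w_2)$ is $(\eta^j,\omega^j)$ if the southwest corner lies in $\Lambda$, and $(\omega^{-j},\eta^j)$ otherwise, where $j$ is an increment of $h$. In either case \eqref{eq:phi} gives
\begin{equation}\label{eq:hirota}
  w_4/w_2=\phi(w_3/w_1).
\end{equation}
This is the Hirota equation.

Put $\alpha_1=1$, $\alpha_2=i$, and $\lambda=(t-i)/(t+i)$. To the half-edge from $y$ to $y+e_k/2$ we attach the number and the matrix
\[
  z=\alpha_k\,w(y)\,w(y+e_k/2),\qquad L=\mat1z{\alpha_k^2\lambda/z}1 .
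\]
Index the sides of the small square by the points of the compass, so that
\[
  z_S=w_1w_2,\qquad z_E=iw_2w_3,\qquad z_N=w_3w_4,\qquad z_W=iw_1w_4 .
\]
Then $z_Sz_N=-z_Ez_W$, and \eqref{eq:hirota} says that $z_S+z_E=z_W+z_N$. Dividing the second relation by the first gives $1/z_N-1/z_W=1/z_S-1/z_E$. Hence the matrices
\[
  L_SL_E=\mat{1-\lambda z_S/z_E}{z_S+z_E}{\lambda/z_S-\lambda/z_E}{1+\lambda z_E/z_S},\qquad
  L_WL_N=\mat{1+\lambda z_W/z_N}{z_W+z_N}{\lambda/z_N-\lambda/z_W}{1-\lambda z_N/z_W}
\]
are equal. Applying this to four small squares, we see that the products of the matrices $L$ along the two boundary paths from $v$ to $v+e_1+e_2$ agree.

Finally, consider an edge of $\ZZ^2$ in the direction $e_k$. Let $r,u,r'$ be the values of $w$ at its initial point, midpoint, and end point, and let $L,L'$ be the matrices of its two halves. With $\rho=r'/r$, we have
\[
  \mat{1/r}001LL'\mat{r'}001=\mat{\rho+\alpha_k^2\lambda}{\alpha_k(1+\rho)u}{\alpha_k\lambda(1+\rho)\bar u}{1+\alpha_k^2\lambda\rho}.
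\]
The quantity $i(\rho-1)/(\rho+1)$ takes the values $0$, $\pm\sqrt{-3}$, $\pm\frac12\sqrt{-3}$ at $\rho=1$, $\eta^{\pm1}$, $\eta^{\pm2}$, so it equals $d$. Multiplying the last matrix by the scalar $(t+i)/(\alpha_k(1+\rho))$ therefore gives
\[
  \mat{t+d}{u(t+i)}{\bar u(t-i)}{t-d}\quad(k=1),\qquad
  \mat{1-td}{u(t+i)}{\bar u(t-i)}{1+td}\quad(k=2).
\]
These are the images of the labels \eqref{eq:labels}. The diagonal factors cancel at the middle vertex of each boundary path and are the same for both paths at the ends, so the lemma follows.
\end{proof}

We now define $\Gamma$. Let $S$ be the set of the two places of $K$ with completions $K_1$ and $K_2$, and put
\[
  T=|t|_{K_1}=|t|_{K_2}^{-1},\qquad \eps_1=1/t\in K_1,\qquad \eps_2=-t\in K_2,
\]
so that $|\eps_k|=1/T$. From here on $m$, and hence $T$, is sufficiently large. Implied constants may depend on $K_2$, but not on $m$ or on the labeling.

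The field $K_k$ contains a square root $\sqrt{1+\eps_k^2}=1+O(T^{-2})$. Let $V_k=K_k\otimes_\QQ\QQ(\omega)$, with basis $1,\sqrt{-3}$, and let $\kappa$ denote conjugation on $V_k$. We let $K(\omega)$ act on $V_k$ by multiplication, and we let $J$ act by
\begin{equation}\label{eq:rep}
  t\sqrt{1+\eps_1^2}\,\kappa\quad\text{on }V_1,\qquad \sqrt{1+\eps_2^2}\,\kappa\quad\text{on }V_2 .
\end{equation}
This gives isomorphisms $B\otimes_KK_k\cong\End(V_k)$, and so an embedding of $B^\times/K^\times$ in $G$.

For a prime $\fq\notin S$, we define a compact open subgroup $U_\fq$ of $B_\fq^\times/K_\fq^\times$. If $\fq\nmid2$, it is the image of the unit group of the order $\cO_\fq[\omega]\oplus\cO_\fq[\omega]J$. If $\fq\mid2$, then $K_\fq=\QQ_2$ and $t$ is a unit there, so $t^2+1$ has valuation $1$ and is not a norm from the unramified extension $\QQ_2(\omega)$. Thus $B_\fq$ is a division algebra, the whole group $B_\fq^\times/K_\fq^\times$ is compact, and we take it for $U_\fq$. Let
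\[
  \Gamma=\{\gamma\in B^\times/K^\times:\gamma\in U_\fq\text{ for all }\fq\notin S\}.
\]

\begin{lem}\label{lem:lattice}
The group $\Gamma$ is an irreducible cocompact lattice in $G$, and it contains all the labels.
\end{lem}

\begin{proof}
The algebra $B$ is a division algebra. We have just seen this unless $K_2=\QQ_2$. In that case $t^2+1\equiv2\pmod3$ is not a norm from $\QQ_3(\omega)$. So $\Gamma$ is an $S$-arithmetic subgroup of an anisotropic form of $\PGL_2$ over $K$, where $S$ contains the archimedean places. Such a group is an irreducible cocompact lattice in the product of the completions at $S$ \cite[Section 5.4]{PR}. For $\fq\notin S$ with $\fq\nmid2$, the labels lie in the order above, and by \eqref{eq:norms} they are units in it.
\end{proof}

\section{Invariant lines}\label{sec:lines}

Give $V_k$ the Euclidean norm if $K_k=\RR$ and the maximum norm if $K_k=\QQ_p$, and give $\PP(V_k)$ the metric $\dist(x,y)=|x\wedge y|/(\|x\|\,\|y\|)$. For an invertible linear map $M$,
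\begin{equation}\label{eq:dist}
  \dist(Mx,My)=|\det M|\,\frac{\|x\|}{\|Mx\|}\,\frac{\|y\|}{\|My\|}\,\dist(x,y).
\end{equation}
As $u$ runs over the cube roots of unity, the six lines $\ell_u^+=K_k\bar u$ and $\ell_u^-=K_k\sqrt{-3}\,\bar u$ are distinct. Fix disjoint closed balls around them, independent of $m$ and not covering $\PP(V_k)$. Let $D_k^\pm$ be the union of the three balls around the lines $\ell_u^\pm$.

\begin{lem}\label{lem:contract}
Let $k\in\{1,2\}$.
\begin{enumerate}[(a)]
\item\label{contract:same} Each of the $15$ possible labels $N_k$ maps $D_k^+$ into itself with Lipschitz constant $O(T^{-2})$, and the $15$ images are disjoint. The same holds for the inverses $N_k^{-1}$ on $D_k^-$.
\item\label{contract:other} For $l\neq k$, the labels $N_l$ lie in a compact subset of $\PGL_2(K_k)$ independent of $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\eps=\eps_k$. By \eqref{eq:labels} and \eqref{eq:rep}, the elements $N_k$ and $N_k^{-1}$ act on $V_k$, up to scalars, as
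\begin{equation}\label{eq:M}
  M=1+\eps d+\sqrt{1+\eps^2}\,u\kappa,\qquad M'=1-\eps d-\sqrt{1+\eps^2}\,u\kappa .
\end{equation}
Both have determinant $-\eps^2(1+d^2)$, of absolute value $\asymp T^{-2}$.

The involution $u\kappa$ acts as $+1$ on $\ell_u^+$ and as $-1$ on $\ell_u^-$. Thus $M$ is within $O(T^{-1})$ of the map $1+u\kappa$, which has image $\ell_u^+$ and kernel $\ell_u^-\notin D_k^+$. It follows that $\|Mx\|\asymp\|x\|$ on the lines of $D_k^+$ and that $MD_k^+\subseteq D_k^+$. The Lipschitz bound now comes from \eqref{eq:dist}. Since
\[
  M\bar u=\bigl(2+\eps d+O(T^{-2})\bigr)\bar u,
\]
the set $MD_k^+$ lies within $O(T^{-2})$ of the line $K_k(2+\eps d)\bar u$. These $15$ lines are at distance $\gg T^{-1}$ from each other, so the images are disjoint. The same argument applies to $M'$ on $D_k^-$, with the lines $K_k(2-\eps d)\sqrt{-3}\,\bar u$.

For $l\neq k$, the element $N_l$ acts on $V_k$, up to a scalar, as $\pm(\eps-d)+\sqrt{1+\eps^2}\,u\kappa$. This map has norm $O(1)$ and determinant $-(1+d^2)$, which proves \ref{contract:other}.
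\end{proof}

Given a labeling and a vertex $v\in\ZZ^2$, we can therefore define four lines $\xi_k^\pm(v)\in D_k^\pm$ by
\begin{align*}
  \{\xi_k^+(v)\}&=\bigcap_{n\geq1}N_k(v)N_k(v+e_k)\cdots N_k(v+(n-1)e_k)\,D_k^+,\\
  \{\xi_k^-(v)\}&=\bigcap_{n\geq1}N_k(v-e_k)^{-1}\cdots N_k(v-ne_k)^{-1}\,D_k^- .
\end{align*}
They depend continuously on the labeling. The set $\cC_k\subset\PP(V_k)$ of all lines $\xi_k^\pm(v)$, over all labelings, is covered for each $n$ by $2\cdot15^n$ sets of diameter at most $(CT^{-2})^n$, where $C$ is a constant. Hence \emph{$\cC_k$ has measure zero.}

Fix a linear form on $V_k$ that vanishes on no line of $D_k^+\cup D_k^-$. Let $g_k(v)$ be the matrix whose columns are the vectors on $\xi_k^+(v)$ and $\xi_k^-(v)$, in that order, at which this form equals $1$. The elements $g(v)=(g_1(v),g_2(v))$ lie in a compact subset of $G$ independent of $m$, of $v$, and of the labeling.

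We measure elements of $A$ by the proper homomorphism
\[
  \log\colon A\to\RR^2,\qquad \bigl(\diag(x_1,y_1),\diag(x_2,y_2)\bigr)\mapsto\bigl(\log|x_1/y_1|,\log|x_2/y_2|\bigr).
\]

\begin{lem}\label{lem:invariant}
For all $k,l\in\{1,2\}$ and $v\in\ZZ^2$, we have
\begin{equation}\label{eq:invariant}
  N_l(v)\,\xi_k^\pm(v+e_l)=\xi_k^\pm(v).
\end{equation}
Thus $a_l(v)=g(v)^{-1}N_l(v)g(v+e_l)$ lies in $A$. Moreover,
\begin{equation}\label{eq:log}
  \log a_l(v)=(2\log T)\,e_l+O(1).
\end{equation}
\end{lem}

\begin{proof}
For $l=k$, equation \eqref{eq:invariant} is immediate from the definition. With $M$ as in \eqref{eq:M}, the diagonal matrix $g_k(v)^{-1}Mg_k(v+e_k)$ has first entry of size $\asymp1$ and determinant of size $\asymp T^{-2}$. So the ratio of its entries has size $\asymp T^2$.

Now let $l\neq k$. By Lemmas \ref{lem:flat} and \ref{lem:lattice} there is a map $\Psi\colon\ZZ^2\to\Gamma$ with $\Psi(v+e_j)=\Psi(v)N_j(v)$ for $j=1,2$. By the previous paragraph, the element
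\[
  g_k(v)^{-1}\Psi(v)^{-1}\Psi(v+ne_k)\,g_k(v+ne_k)\in\PGL_2(K_k)
\]
is diagonal, and the ratio of its entries tends to $\infty$ as $n\to+\infty$ and to $0$ as $n\to-\infty$. Consequently, if $x_n\in\PP(V_k)$ stays a fixed positive distance away from both lines $\xi_k^\pm(v+ne_k)$, then
\begin{equation}\label{eq:limit}
  \Psi(v+ne_k)\,x_n\longrightarrow\Psi(v)\,\xi_k^\pm(v)\qquad(n\to\pm\infty).
\end{equation}
Choose $x_n$ to stay a fixed positive distance away from these two lines and also from the two lines $N_l(v+ne_k)\,\xi_k^\pm(v+e_l+ne_k)$. Since there are finitely many labels, the lines $x_n'=N_l(v+ne_k)^{-1}x_n$ stay a fixed positive distance away from $\xi_k^\pm(v+e_l+ne_k)$. But
\[
  \Psi(v+ne_k)\,x_n=\Psi(v+e_l+ne_k)\,x_n'.
\]
Applying \eqref{eq:limit} at $v$ and at $v+e_l$ gives $\Psi(v)\xi_k^\pm(v)=\Psi(v+e_l)\xi_k^\pm(v+e_l)$, which is \eqref{eq:invariant}. Finally, the $k$th coordinate of $\log a_l(v)$ is $O(1)$ by Lemma \ref{lem:contract}\ref{contract:other}.
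\end{proof}

\begin{lem}\label{lem:injective}
The coset $g(0)A$ determines the labeling.
\end{lem}

\begin{proof}
The coset determines the four lines $\xi_k^\pm(0)$. By the disjointness in Lemma \ref{lem:contract}\ref{contract:same}, the four lines at a vertex determine the pairs $(d,u)$ on the four edges at that vertex. By \eqref{eq:invariant}, they then determine the lines at the neighboring vertices. By induction we recover $u$ on every edge, hence $h^*$, and hence $h$.
\end{proof}

\section{The orbit of a labeling}\label{sec:orbits}

We now show the dependence on the labeling $\sigma\in\Sigma$ in the notation, and we put $x_\sigma(v)=\Gamma g_\sigma(v)\in X$. The map $\sigma\mapsto x_\sigma(0)$ is continuous, and $x_\sigma(v)=x_{\tau_v\sigma}(0)$. Since the labels lie in $\Gamma$, Lemma \ref{lem:invariant} gives
\begin{equation}\label{eq:move}
  x_\sigma(v+e_l)=x_\sigma(v)\,a_l(v).
\end{equation}
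So all the points $x_\sigma(v)$ lie on one $A$-orbit, which we call $O_\sigma$. Let $A_0$ be the compact set of $a\in A$ for which both coordinates of $\log a$ have absolute value at most $2\log T$.

\begin{lem}\label{lem:cover}
For every labeling $\sigma$, we have $O_\sigma=\bigcup_{v\in\ZZ^2}x_\sigma(v)A_0$. Consequently, if $\Omega\subseteq\Sigma$ is closed and translation invariant, then
\[
  Y(\Omega)=\bigcup_{\sigma\in\Omega}O_\sigma
\]
is a closed $A$-invariant subset of $X$.
\end{lem}

\begin{proof}
Write a point of $O_\sigma$ as $x_\sigma(v)a$. By \eqref{eq:move}, it also equals
\[
  x_\sigma(v+e_l)\cdot a_l(v)^{-1}a\qquad\text{and}\qquad x_\sigma(v-e_l)\cdot a_l(v-e_l)a .
\]
Suppose that the $l$th coordinate of $\log a$ exceeds $2\log T$ in absolute value. By \eqref{eq:log}, one of these two rewritings lowers the $\ell^1$-norm of $\log a$ by $2\log T-O(1)\geq1$. After finitely many rewritings we have $a\in A_0$. This proves the first assertion. It shows that $Y(\Omega)$ is the image of the compact set $\Omega\times A_0$ under the continuous map $(\sigma,a)\mapsto x_\sigma(0)a$.
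\end{proof}

\begin{lem}\label{lem:fibers}
An $A$-orbit equals $O_\sigma$ for at most countably many $\sigma$, and a compact $A$-orbit for at most finitely many. The orbit $O_\sigma$ is compact if and only if $\sigma$ has finitely many translates.
\end{lem}

\begin{proof}
If $O_\sigma=\Gamma gA$, then $g_\sigma(0)A=\gamma gA$ for some $\gamma\in\Gamma$. By Lemma \ref{lem:injective}, $\gamma$ determines $\sigma$. This proves countability.

If the orbit is compact, it equals $\Gamma gE$ for a compact set $E\subset A$, and we can choose $\gamma\in g_\sigma(0)E^{-1}g^{-1}$. This confines $\gamma$ to a compact subset of $G$ independent of $\sigma$, and so to a finite set.

All translates of $\sigma$ have the same orbit, so there are finitely many of them when $O_\sigma$ is compact. The converse follows from Lemma \ref{lem:cover}.
\end{proof}

Let $Y=Y(\Sigma)$.

\begin{lem}\label{lem:small}
The set $Y$ has Haar measure zero, and every homogeneous subset of $Y$ is a union of compact $A$-orbits.
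\end{lem}

\begin{proof}
If $\Gamma(g_1,g_2)\in Y$, then the lines spanned by the columns of $g_k$ lie in $\Gamma\cC_k$. This is a countable union of null sets, so $Y$ is null. It also follows that $Y$ contains no orbit of a root group, that is, of the group of upper or of lower unipotent matrices in one factor of $G$. Indeed, along such an orbit one of the columns spans every line of $V_k$ but one.

Let $xL\subseteq Y$ be homogeneous. We claim that $A$ is open in $L$. If not, then for some $k$ there are elements $\gamma_n\to1$ of $L$ whose $k$th components lie outside $A_k$. For large $n$ these components lie outside the normalizer of $A_k$, in which $A_k$ is open. Take $a\in A_k$ with $a^2\neq1$. The elements $\gamma_na\gamma_n^{-1}$ belong to the closed subgroup $L_k=L\cap\PGL_2(K_k)$, they tend to $a$, and for large $n$ they lie outside $A_k$. So $A_k$ is not open in $L_k$.

By Cartan's theorem, which holds over $\RR$ and over $\QQ_p$, the group $L_k$ is a Lie subgroup. Its Lie algebra is stable under $A_k$ and strictly contains that of $A_k$, so it contains a root space. Exponentiating and conjugating by $A_k$, we find that $L$ contains a root group. This contradicts the first paragraph and proves the claim.

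Since $xL$ is closed, the map $L\to xL$ is open. Hence the $A$-orbits in $xL$ are open in $xL$. They are therefore also closed, and so compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lattice $\Gamma$ is given by Lemma \ref{lem:lattice}. By Lemmas \ref{lem:cover} and \ref{lem:small}, the set $Y$ is closed, $A$-invariant, and null.

For a sequence of signs $\bfs$, let $\Sigma_\bfs$ be the set of labelings whose height function lies in $\cH_\bfs$. By Proposition \ref{prop:height}\ref{height:aper}, this set is nonempty, closed, and translation invariant, and each of its elements has infinitely many translates. By Lemmas \ref{lem:cover} and \ref{lem:fibers}, the set $Y(\Sigma_\bfs)$ is nonempty, closed, $A$-invariant, and aperiodic. Choose a minimal set $Z_\bfs$ inside it. By Lemma \ref{lem:small}, $Z_\bfs$ contains no homogeneous set.

The sets $\Sigma_\bfs$ are pairwise disjoint. So, by Lemma \ref{lem:fibers}, a given orbit lies in $Y(\Sigma_\bfs)$ for at most countably many $\bfs$. Thus the map $\bfs\mapsto Z_\bfs$ has countable fibers and takes $2^{\aleph_0}$ values. This proves \ref{main:min}.

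Since $A$ is abelian, each compact set $Z_\bfs$ supports an $A$-invariant ergodic probability measure. This measure is not homogeneous, because its support is not. Distinct minimal sets are disjoint, so we obtain \ref{main:meas}.

Finally, Proposition \ref{prop:height}\ref{height:per} supplies infinitely many height functions with finitely many translates. Each has three conjugates, so there are infinitely many labelings with finitely many translates. By Lemma \ref{lem:fibers} their orbits are compact, and infinitely many of these orbits are distinct. This proves \ref{main:per}.
\end{proof}

\section{Unanswered questions}

Theorem \ref{thm:main} settles Question \ref{qn:main} as a general assertion about each group $G$, but it concerns particular lattices. The following cases are not covered by it.
\begin{enumerate}
\item Does every irreducible cocompact lattice in $G$ admit an aperiodic minimal set? Our labels tie $\Gamma$ to the algebra $(-3,t^2+1)$.
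\item Is there an aperiodic compact invariant set for $\Gamma=\PGL_2(\ZZ[1/p])$? The algebra \eqref{eq:B} is never split when $t$ is a power of $p$, so our result says nothing about the $p$-adic Littlewood conjecture.
\item Are there examples for two non-archimedean factors, as in \cite{Mozes}, or for three or more factors? Our labels degenerate at just two values of $t$, namely $0$ and $\infty$, and each value accounts for one factor.
\item Are the minimal sets $Z_\bfs$ uniquely ergodic? Can all minimal sets in $X$ be described by substitutions?
\end{enumerate}

\appendix
\section{Examples}

Table \ref{tab:height} shows the first two iterates of $S_1$ on the zero function. Table \ref{tab:squares} shows three instances of Lemma \ref{lem:flat}, which can be checked directly from \eqref{eq:B}. The factor $3$ in the substitution reflects the identity
\[
  (t+J)(t+\omega J)(t+J)=t^3+J',\qquad J'=(t^2+\bar\omega)J,\qquad J'^2=t^6+1,
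\]
in which a product of three labels for the parameter $t$ is a single label for the parameter $t^3$.

\begin{table}[ht]
\[
\begin{array}{c|rr}
  n_2\backslash n_1&0&1\\ \hline
  0&0&1\\
  1&-1&0
\end{array}
\qquad\qquad
\begin{array}{c|rrrrr}
  n_2\backslash n_1&0&1&2&3&4\\ \hline
  0&0&-1&-1&-1&0\\
  1&1&0&-1&0&-1\\
  2&1&1&0&0&0\\
  3&1&0&0&0&1\\
  4&0&1&0&-1&0
\end{array}
\]
\caption{The values of $S_10$ and $S_1^20$ at $n_1f_1+n_2f_2$. Both functions are even in each variable, with periods $3$ and $9$ respectively.}
\label{tab:height}
\end{table}

\begin{table}[ht]
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l}
  \text{Heights}&\text{Relation}\\ \hline
  (0,0,0,0)&(t+J)(1+J)=(1+J)(t+J)\\
  (-1,-1,0,-1)&(t+J)(1-t\sqrt{-3}+\bar\omega J)=(1+\omega J)(t+\sqrt{-3}+\bar\omega J)\\
  (-1,1,0,0)&-2(t+\tfrac12\sqrt{-3}+J)(1+t\sqrt{-3}+\omega J)=(1-t\sqrt{-3}+\omega J)(t+\omega J)
\end{array}
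\]
\caption{Relations around a unit square. The heights of the corners, relative to the center, are listed counterclockwise from the southwest, and $u=1$ on the southern edge.}
\label{tab:squares}
\end{table}

\end{document}
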